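\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\I}{\mathcal{I}}
\newcommand{\W}{\mathcal{W}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}

\title{Propagation in the non-local cane toads equation:\\ accelerating fronts and travelling waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the large time behaviour of an invading population whose motility is unbounded and heritable, and whose growth is limited by the macroscopic density. The equation has no comparison principle, and the position of its front was known only in a weak sense. We prove that there is a single front, located at $(\alpha^*+o(1))t^{3/2}$, behind which the density tends to one and the motility concentrates on a multiple of $x^{2/3}$. On the scale $t^{1/2}$ the front converges to a Fisher-KPP travelling wave whose speed is strictly larger than the minimal one. The proof rests on a Lyapunov functional built from the Fisher information and on a weak-strong stability estimate.
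\end{abstract}

\section{Introduction}

This article describes the invasion fronts of the cane toads equation,
\begin{equation}\label{eq:main}
\left\{\begin{array}{ll}
\partial_t f=\theta\,\partial_{xx}f+\partial_{\theta\theta}f+f(1-\rho), & (t,x,\theta)\in\R_+\times\R\times(1,\infty),\smallskip\\
\partial_\theta f(t,x,1)=0,\quad f(0,x,\theta)=f^0(x,\theta).
\end{array}\right.
\end{equation}
The unknown $f$ is the density of individuals with position $x$ and motility (or trait) $\theta$, and $\rho(t,x)=\int_1^\infty f\,d\theta$ is the macroscopic density. Offspring inherit the trait of their parent up to mutations. All individuals at the same place compete, whatever their traits. We always assume that
\begin{equation}\label{eq:init}
0\le f^0\le C_0{\bf 1}_{\{x\le C_0,\ \theta\le C_0\}},\qquad \iint f^0>0 .
\end{equation}

Our starting point is the work of Bouin, Calvez and Nadin \cite{BCN} on the kinetic equation
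\[ \partial_tg+v\partial_xg=M(v)\rho_g-g+r\rho_g(M(v)-g). \]
They showed that bounded velocities produce travelling waves, whereas Gaussian velocities produce a front of order $t^{3/2}$. The constant was later computed in \cite{BCGN}. In that model newborns draw a fresh velocity, and solutions can be compared. As noted in \cite{BCN}, acceleration had also been conjectured when motility is heritable. This is the model \eqref{eq:main}, proposed in \cite{BCMV,toads} to explain the accelerating invasion of Australia by cane toads \cite{Phillips}. It has no comparison principle: slow individuals hinder the fast ones which drive the invasion.

For bounded traits, travelling waves were constructed in \cite{BC}, the spreading speed was obtained in \cite{Turanova}, and the logarithmic delay in \cite{BHR2}. For unbounded traits, the formal analysis of \cite{toads} predicted a front at $\frac43t^{3/2}$, with traits sorted in space behind it. Berestycki, Mouhot and Raoul \cite{BMR} and Bouin, Henderson and Ryzhik \cite{BHR} confirmed this position when competition is local in $\theta$. The order of magnitude $t^{3/2}$ for \eqref{eq:main} was obtained, in a weak sense, in \cite{BHR}.

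The closest work is that of Calvez, Henderson, Mirrahimi, Turanova and Dumont \cite{CHMTD}. They discovered that the constant $4/3$ is wrong for \eqref{eq:main}, because the ancestors of the leading individuals must avoid the saturated zone. They identified a smaller constant $\alpha^*\approx1.315$, and placed it between a lower limit of one rescaled level set of $\rho$ and an upper limit of another. This gives the position of the front if the front is sharp and its rescaled position converges. To our knowledge both properties have remained open, as have the shape of the front and the state of the population behind it.

Our purpose is to settle these questions. The constants involved come from a convex problem.

\begin{defi}\label{def:const}
For $p\geq0$ nonincreasing on $(0,1)$, write $q(s)=\int_s^1p^2$. From now on $p$ is the maximiser of
\[ m=\max\left\{\frac32\int_0^1\sqrt s\,p(s)\,ds\ :\ \int_0^1q^2\le\frac13\right\}. \]
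We set
\[ \alpha^*=\frac4{3m},\qquad c^*=\frac32\alpha^*,\qquad \theta^*=2\int_0^1q,\qquad \lambda=p(1^-). \]
\end{defi}

Section \ref{sec:var} shows that this problem is dual to the one which defines $\alpha^*$ in \cite{CHMTD}.

\subsection*{Position of the accelerating front.}

\begin{thm}\label{thm:spread}
Assume \eqref{eq:init}. For all $\eps>0$,
\[ \lim_{t\to\infty}\ \sup_{\eps t^{3/2}\le x\le(\alpha^*-\eps)t^{3/2}}|\rho(t,x)-1|=0,\qquad
\lim_{t\to\infty}\ \sup_{x\ge(\alpha^*+\eps)t^{3/2}}\rho(t,x)=0, \]
and the second convergence is exponentially fast.
\end{thm}

\subsection*{Spatial sorting.}

Each location keeps the trait that the front carried when it passed.

\begin{thm}\label{thm:sort}
Assume \eqref{eq:init}. For all $\eps>0$,
\[ \lim_{t\to\infty}\ \sup_{x\ge\eps t^{3/2}}\int_{|\theta-\theta^*(x/\alpha^*)^{2/3}|\ge\eps t}f(t,x,\theta)\,d\theta=0 . \]
\end{thm}

\subsection*{Convergence to a travelling wave.}

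Near the front almost all individuals have a trait close to $\theta^*t$. In the variable $y=x/\sqrt t$ one thus expects the Fisher-KPP equation
\begin{equation}\label{eq:KPP}
\partial_su=\theta^*\partial_{yy}u+u(1-u).
\end{equation}
We shall see that
\begin{equation}\label{eq:disp}
\lambda c^*=1+\theta^*\lambda^2,\qquad \theta^*\lambda^2<1,\qquad\text{hence}\quad c^*>2\sqrt{\theta^*}>2\theta^*\lambda .
\end{equation}
Therefore \eqref{eq:KPP} has a unique decreasing wave $U(y-c^*s)$ joining $1$ to $0$ with $U(0)=\frac12$, and $e^{\lambda z}U(z)$ has a positive limit at $+\infty$ \cite{KPP,AW}.

\begin{thm}\label{thm:wave}
Assume \eqref{eq:init}, and let $X(t)=\max\{x:\rho(t,x)=\frac12\}$ for large $t$. Then $X(t)\sim\alpha^*t^{3/2}$ and, for all $\eps>0$,
\[ \lim_{t\to\infty}\ \sup_{x\ge\eps t^{3/2}}\left|\rho(t,x)-U\left(\frac{x-X(t)}{\sqrt t}\right)\right|=0 . \]
\end{thm}

\begin{rmq}
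Compactly supported data select a wave which is not the slowest one, in contrast with the Fisher-KPP equation itself. For such data the theorems also hold for $x<0$, and with Lemma \ref{lem:apriori} they give $\rho(t,t^{3/2}\,\cdot)\to{\bf 1}_{(-\alpha^*,\alpha^*)}$ in $L^1(\R)$. We make no pointwise claim in the zone $x=o(t^{3/2})$, and we do not compute lower order terms in $X(t)$.
\end{rmq}

\subsection*{Relaxation when the set of traits is bounded.}

The main difficulty is to show that saturation is effective everywhere behind the front. An estimate in the mean is not enough, since fast individuals could travel inside a thin moving hole of $\rho$. We first exclude such holes when the diffusivities differ by a factor less than three.

\begin{prop}\label{prop:relax}
Let $1<d_1<d_2<3$, let $S$ be a compact interval and let $d:S\to[d_1,d_2]$ be smooth. Let $g\ge0$ solve
\begin{equation}\label{eq:aux}
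\partial_tg=d(\theta)\partial_{yy}g+\partial_{\theta\theta}g+g(1-\rho_g),\qquad \rho_g=\int_Sg\,d\theta,
\end{equation}
on $\R\times S$, with Neumann conditions and a bounded initial datum. Assume that for some $R\ge1$,
\[ (\forall y\in\R)\qquad \rho_g(0,y)\le R,\qquad \int_{y-R}^{y+R}\rho_g(0,y')\,dy'\ge e^{-R}. \]
Then for all $\eta>0$ one has $\sup_y|\rho_g(t,y)-1|\le\eta$ for $t\ge C_\eta R$, where $C_\eta$ depends only on $\eta,d_1,d_2$.
\end{prop}

Linear estimates show that the traits near the front satisfy this restriction. A weak-strong estimate then shows that a saturated zone stays saturated, whatever happens further back. Finally, if the front is at most $\alpha^*+\delta$ in the self-similar scale, then saturation holds up to $\alpha^*-\delta$, and this forces the front to be at most $\alpha^*+\delta/2$. Hence $\delta=0$.

The role of trajectories constrained by the front was discovered in \cite{CHMTD}, and a probabilistic representation of the model was used in \cite{BMR}. Our Lyapunov functional is found by integrations by parts in the spirit of \cite{JM}. The weak-strong estimate is a variant of the relative entropy method \cite{Dafermos,MMP}.

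\section{Preliminary results}

We write $V=1-\rho$, $G_A(x)=(4\pi A)^{-1/2}e^{-x^2/4A}$ and $\phi=1/\cosh$, so that $|\phi'|,|\phi''|\le\phi$ and $\int\phi=\pi$. Positive constants $C,c$ may change from line to line. A quantity is \emph{negligible} if it is exponentially small in the large time parameter.

The function $e^{2t-\theta}$ is a supersolution of the linearised equation. A standard fixed point argument thus gives a unique global solution of \eqref{eq:main} such that
\begin{equation}\label{eq:crude}
0\le f\le Ce^{2t-\theta}.
\end{equation}
It is positive and classical for $t>0$.

Let $B^1,B^2$ be independent Brownian motions of variance $2t$. The symmetric operator $\theta\partial_{xx}+\partial_{\theta\theta}$ generates the process
\[ \Theta_t=1+|\theta-1+B^1(t)|,\qquad Y_t=x+B^2(A_t),\qquad\text{where } A_t=\int_0^t\Theta_s\,ds . \]
Let $P_t$ be its semigroup. Given $\Theta$, the displacement $Y_t-x$ has density $G_{A_t}$, so the kernel of $P_t$ is a mixture of Gaussians in $x$. We have
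\begin{equation}\label{eq:duh}
f(t)=P_hf(t-h)+\int_0^hP_\tau(Vf)(t-\tau)\,d\tau,\qquad f(t)\le e^hP_hf(t-h).
\end{equation}
Let $\E$ denote expectation followed by integration of the starting point against $f^0$. The Feynman-Kac formula reads
\begin{equation}\label{eq:FK}
\iint\varphi f(t)=\E\left[\W_t\,\varphi(Y_t,\Theta_t)\right],\qquad \W_t=\exp\int_0^tV(s,Y_s)\,ds .
\end{equation}
Since $A_\tau\ge\tau$ and $x^2/4A\ge|x|/\sqrt T-A/T$, the process started from a trait $\theta\le3T$, with $T\ge1$, satisfies
\begin{equation}\label{eq:kernel}
E\left[G_{A_\tau}(x)\right]\le C\tau^{-1/2}e^{-|x|/\sqrt T},\qquad 0<\tau\le1 .
\end{equation}
The next two Lemmas are proved in the Appendix.

\begin{lem}[A priori bounds]\label{lem:apriori}
For $t\ge2$ and $x\in\R$,
\[ \int_\R\rho(t,x+y\sqrt t)\phi(y)\,dy\le C,\qquad \rho(t,x)\le C\sqrt t,\qquad \int_1^\infty|\partial_xf(t,x,\theta)|\,d\theta\le Ct . \]
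\end{lem}

By the last bound, if the mass of $f(t)$ in a set $[x_t,\infty)\times S_t$ is negligible, then so is $\sup_{x\ge x_t}\int_{S_t}f\,d\theta$. We use this without further comment.

Let $\gamma_t(s)=(t^{-3/2}Y_{st},t^{-1}\Theta_{st})$, $s\in[0,1]$, be the rescaled path. For a continuous path $\gamma=(\xi,\vt)$ with $\vt\ge0$, and for $a\ge0$, define
\[ \I(\gamma)=\int_0^1\Big(\frac{\dot\xi^2}{4\vt}+\frac{\dot\vt^2}4\Big)ds,\qquad
\I_a(\gamma)=\I(\gamma)+\left|\{s:0<\xi(s)<as^{3/2}\}\right| . \]
Here $0/0=0$, and $\I=+\infty$ unless $\gamma$ is absolutely continuous with $\xi(0)\le0$ and $\vt(0)=0$. We say that $a$ is \emph{saturated} if, for all $\eps>0$, $\rho\to1$ uniformly on $\eps t^{3/2}\le x\le(a-\eps)t^{3/2}$. The value $a=0$ is trivially saturated.

\begin{lem}[Large deviations]\label{lem:LD}
Let $a$ be saturated, and let $F\subset\{\xi(1)\ge1\}$ be closed for the uniform norm. If $\inf_F\I_a>1$, then $\E[\W_t;\gamma_t\in F]$ is negligible.
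\end{lem}

From $\dot\xi^2/4\vt\ge\dot\xi-\vt$ and $\int\vt=\int(1-s)\dot\vt$ we get
\[ \I\ge\xi(1)-\frac13+\int_0^1\Big(\frac{\dot\vt}2-(1-s)\Big)^2ds\ge\xi(1)-\frac13+\frac{(\vt(1)-1)^2}4 . \]
Since $1.28-\frac13+\frac14(0.47)^2>1$, Lemma \ref{lem:LD} with $a=0$ shows that the mass of $f(t)$ is negligible in
\begin{equation}\label{eq:linear}
\left\{x\ge(\tfrac43+\eps)t^{3/2}\right\}\quad\text{and in}\quad\left\{x\ge1.28\,t^{3/2},\ \theta/t\notin[0.53,1.47]\right\}.
\end{equation}
What matters here is that $1.47<3\times0.53$.

\section{The optimal trajectory}\label{sec:var}

\begin{lem}\label{lem:opt}
The maximiser $p$ exists and is unique. It is continuous, $\sqrt s\,p(s)$ is nondecreasing, $0<\lambda\le1$ and $\lambda<m\le\frac32\lambda$. Moreover \eqref{eq:disp} holds, and
\begin{equation}\label{eq:num}
\alpha^*\le\tfrac43,\qquad \tfrac34(\alpha^*)^2>1.28 .
\end{equation}
The path $\gamma^*=(\xi^*,\vt^*)$ defined by $\vt^*(s)=2\int_0^sq$ and $\xi^*(s)=2\int_0^s\vt^*p$ satisfies
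\[ \I(\gamma^*)=1,\qquad \gamma^*(1)=(\alpha^*,\theta^*),\qquad \Delta(s):=\xi^*(s)-\alpha^*s^{3/2}\ge0 . \]
Finally, there is $\sigma\in(0,1)$ such that $p=\lambda$ and $\Delta(s)\ge c(1-s)$ on $[\sigma,1)$.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{lem:opt}]
\textbf{\# Step 1: Existence and bounds.} For an admissible $p$ we have $q(s')\ge(s-s')p(s)^2$ when $s'<s$, hence $p(s)\le s^{-3/4}$. Helly's theorem, dominated convergence and Fatou's lemma give a maximiser, with $\int q^2=\frac13$. It is unique because $p\mapsto\int q^2$ is strictly convex. The choice $p\equiv1$ gives $m\ge1$. By the Cauchy-Schwarz inequality,
\[ \int_0^1s(2-s)p^2=\int_0^12(1-s)q\le\frac23,\qquad m^2\le\frac94\cdot\frac23\int_0^1\frac{ds}{2-s}=\frac32\log2 . \]
Thus $\frac34(\alpha^*)^2\ge8/(9\log2)>1.28$. Also $\int\vt^*p^2=2\int q^2$, so that $\I(\gamma^*)=\int(\vt^*p^2+q^2)=1$.

\medskip\noindent\textbf{\# Step 2: Optimality conditions.} By homogeneity, $p$ maximises $c^*\int\sqrt s\,p-\int q^2$ among all nonnegative nonincreasing functions. The derivative of this functional in a direction $h$ is $-\int h\dot\Delta$. Taking $h={\bf 1}_{(0,s)}$ gives $\Delta\ge0$. Write $p(s)=\mu([s,1])$ for a measure $\mu\ge0$ on $(0,1]$. Taking $h=\pm p$ gives $\int\Delta\,d\mu=0$.

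At a point $s<1$ of the support of $\mu$ the function $\Delta$ is therefore minimal, so
\[ 2\vt^*(s)p(s^-)\le c^*\sqrt s\le2\vt^*(s)p(s^+). \]
Hence $p$ is continuous, and $\sqrt s\,p=c^*s/(2\vt^*)$ on the support of $\mu$ in $(0,1)$. This quantity is nondecreasing since $\vt^*$ is concave. Off the support, $p$ is locally constant. So $\sqrt s\,p$ is nondecreasing on $(0,1)$. It follows that $\mu(\{1\})=\lambda\in(0,1]$, that $\Delta(1)=0$, and that $m\le\frac32\lambda$. Moreover $p$ is locally Lipschitz, with
\begin{equation}\label{eq:pprime}
0\le-p'\le\frac p{2s}\le\frac12s^{-3/2}.
\end{equation}
If $p$ were constant we would have $\xi^*=O(s^2)$, contradicting $\Delta\ge0$. Hence $m>\lambda$.

\medskip\noindent\textbf{\# Step 3: The dispersion relation.} The function $H=\vt^*p^2+q^2$ satisfies $H'=2\vt^*pp'=c^*\sqrt s\,p'$ almost everywhere. Therefore
\[ 1=\int_0^1H=H(1)-\int_0^1sH'=\theta^*\lambda^2+c^*(m-\lambda). \]
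As $c^*m=2$ and $m>\lambda$, this is \eqref{eq:disp}. Finally $\dot\Delta(1)=2\theta^*\lambda-c^*<0$. So $\Delta\ge c(1-s)$ on some $[\sigma,1)$, where $\mu$ must vanish.
\end{proof}

The next estimate says that nothing is gained by entering the saturated zone. It charges no penalty in $\{\xi\le0\}$, where we shall have no information on $\rho$.

\begin{lem}\label{lem:path}
Let $1\le a\le\alpha^*$ and $\xi(1)\ge a$. Then
\[ \I_a(\gamma)\ge1+\lambda(\xi(1)-\alpha^*)-\frac\lambda2(\alpha^*-a). \]
If $a=\alpha^*$ and $\I_a(\gamma)\le1$, then $\gamma=\gamma^*$.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{lem:path}]
We may assume $\I(\gamma)<\infty$, so that $\vt=O(s^{1/2})$ and $\xi-\xi(0)=O(s^{3/4})$. Let $\tilde p=O(s^{-1/2})$ and $\tilde q=\int_s^1\tilde p^2$. We have
\[ \frac{\dot\xi^2}{4\vt}\ge\tilde p\dot\xi-\vt\tilde p^2,\qquad \frac{\dot\vt^2}4\ge\tilde q\dot\vt-\tilde q^2,\qquad \int_0^1\tilde q\dot\vt=\int_0^1\vt\tilde p^2 . \]
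Hence
\begin{equation}\label{eq:dual}
\I(\gamma)\ge\int_0^1\tilde p\,\dot\xi-\int_0^1\tilde q^2 .
\end{equation}
Let $s_0$ be the last zero of $\xi$, and let $s_1$ be the first time $s\ge s_0$ at which $\xi=as^{3/2}$. We take $\tilde p=p$ on $(s_1,1)$. An integration by parts and \eqref{eq:pprime} give
\begin{align}
\int_{s_1}^1p\left(\dot\xi-\tfrac32a\sqrt s\right)&=\lambda(\xi(1)-a)+\int_{s_1}^1|p'|\,(\xi-as^{3/2})\nonumber\\
&\ge\lambda(\xi(1)-a)-\left|\{s>s_1:0<\xi<as^{3/2}\}\right|.\label{eq:late}
\end{align}

Suppose that $s_1>0$. Put
\[ \Sigma=\frac1{s_1}\int_0^{s_1}sp^2\in(0,1],\qquad \tau=\frac{s_1-s_0}{s_1}>0,\qquad b=a\sqrt\Sigma<2 . \]
We take $\tilde p=0$ on $(0,s_0)$ and $\tilde p^2=\Sigma/(s_1-s_0)$ on $(s_0,s_1)$. On $(0,s_1)$ we have $\tilde q\le q(s_1)+\Sigma$, which is the mean of $q$ over this interval. So $\int_0^1\tilde q^2\le\frac13$ by Jensen's inequality. The whole interval $(s_0,s_1)$ is penalised, and
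\begin{equation}\label{eq:early}
\int_0^{s_1}\tilde p\,\dot\xi+(s_1-s_0)=s_1\Big(\frac b{\sqrt\tau}+\tau\Big)\ge3s_1\Big(\frac b2\Big)^{2/3}>\frac32s_1b\ge\frac32a\int_0^{s_1}\sqrt s\,p .
\end{equation}

Whether or not $s_1>0$, we obtain from \eqref{eq:dual}--\eqref{eq:early}
\[ \I_a\ge am+\lambda(\xi(1)-a)-\tfrac13=1+\lambda(\xi(1)-\alpha^*)-(m-\lambda)(\alpha^*-a), \]
and $m-\lambda\le\lambda/2$. If $a=\alpha^*$ and $\I_a\le1$, then $s_1=0$ since \eqref{eq:early} is strict, and equality holds in \eqref{eq:dual}. This means $\xi(0)=0$, $\dot\vt=2q$ and $\dot\xi=2\vt p$.
\end{proof}

\section{Relaxation for bounded traits}

\begin{proof}[\bf Proof of Proposition \ref{prop:relax}]
In this proof $V=1-\rho_g$, and constants depend only on $d_1,d_2$. We let $P_\tau$ be the semigroup of $d\,\partial_{yy}+\partial_{\theta\theta}$. Then \eqref{eq:duh} holds for $g$. The kernel of $P_\tau$ is a mixture of Gaussians $G_A$ with $\tau\le A\le3\tau$, for which
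\[ cG_\tau\le G_A\le CG_{4\tau},\qquad (G_A')^2/G_A\le C\tau^{-1}G_{4\tau}. \]

\noindent\textbf{\# Step 1: Upper bounds.} By \eqref{eq:duh}, $\rho_g\le CR$ for $t\le2$. The function $N=\int\rho_g\,\phi(\cdot-y_0)$ satisfies $N'\le4N-N^2/\pi$, so $N\le C$ for $t\ge1$. Using \eqref{eq:duh} again, $\rho_g\le C$ for $t\ge2$.

Let $t\ge3$ and $\tau\le1$. Define $\tilde P_\tau$ by replacing $G_A$ with $(G_A')^2/G_A$ in the kernel. The Cauchy-Schwarz inequality gives $|\partial_yP_\tau h|^2\le P_\tau|h|\cdot\tilde P_\tau|h|$. Since $\rho_g$ is bounded, $P_\tau g(t-\tau)\le Cg(t)$ and $\int\tilde P_\tau g(t-\tau)\,d\theta\le C/\tau$. We differentiate \eqref{eq:duh} in $y$, divide by $\sqrt g$ and take the norm in $L^2(S)$. This yields
\begin{equation}\label{eq:fisher}
\int_S\frac{(\partial_yg)^2}g\,d\theta\le C,\qquad\text{hence}\quad|\partial_y\rho_g|\le\int_S|\partial_yg|\,d\theta\le C\qquad(t\ge3).
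\end{equation}

\noindent\textbf{\# Step 2: Lower bound.} By Step 1, $g(3R)\ge e^{-CR}P_{3R}g(0)$, so that $\rho_g(3R,\cdot)\ge e^{-CR}$. Let $\chi=\cos((y-y_0)/3)$ for $|y-y_0|\le3\pi/2$, extended by zero, and now let $N=\int\rho_g\chi$. Since $\chi''\ge-\chi/9$,
\[ N'\ge\Big(\frac23-\sup_{\operatorname{supp}\chi}\rho_g\Big)N . \]
By \eqref{eq:fisher}, the supremum is at most $\frac13$ whenever $N\le c$. Hence $N\ge c$ for $t\ge CR$ and all $y_0$. As $g(t)\ge cP_1g(t-1)$, there is $t_1\le CR$ such that $\rho_g\ge c$ for $t\ge t_1$.

\medskip\noindent\textbf{\# Step 3: The Lyapunov functional.} Let $w=\partial_y\log g$ and $z=\partial_yw$. By the Harnack inequality and Schauder estimates on the strip, the derivatives of $\log g$ used below are bounded. These bounds depend on $S$ and $d$, and serve only to justify the integrations by parts. Direct computation gives
\begin{align*}
(\partial_t-d\,\partial_{yy}-\partial_{\theta\theta})(gw^2)&=-2g\left(dz^2+(\partial_\theta w)^2\right)+Vgw^2+2\,\partial_yV\,\partial_yg,\\
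\partial_t\left(\tfrac12V^2\right)&=-\int_Sg\left(V^2+dV(z+w^2)\right)d\theta,\\
\partial_y(gw^3)&=g(w^4+3w^2z).
\end{align*}
The last term of the first line has integral $-2(\partial_y\rho_g)^2\le0$ over $S$. For $\ell\ge1$ let $\phi_\ell=\phi((y-y_0)/\ell)$ and
\[ \mathcal F(t)=\int_\R\Big(\int_Sgw^2\,d\theta+\frac12V^2\Big)\phi_\ell\,dy . \]
We use the third identity with the multiplier $d(d-1)/6$, and find
\[ \mathcal F'\le-\iint g\,\mathcal Q\,\phi_\ell+\iint g\Big(d\,w^2\phi_\ell''-\frac{d(d-1)}6w^3\phi_\ell'\Big), \]
where
\begin{align*}
\mathcal Q&=2dz^2+V^2+V\left(dz+(d-1)w^2\right)+\frac{d(d-1)}6(w^4+3w^2z)\\
&=\Big(V+\frac{dz+(d-1)w^2}2\Big)^2+\frac{d(8-d)}4z^2+\frac{(d-1)(3-d)}{12}w^4 .
\end{align*}
Since $d\in[d_1,d_2]\subset(1,3)$, we have $\mathcal Q\ge c(V^2+w^4)$. Young's inequality and $c\le\rho_g\le C$ then give, for $t\ge t_1$,
\[ \mathcal F'\le-c\iint g(V^2+w^4)\phi_\ell+C\ell^{-3}\le-c\ell^{-2}\mathcal F+C\ell^{-3}. \]
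By \eqref{eq:fisher}, $\mathcal F(t_1)\le C\ell$. Therefore $\mathcal F(t)\le C/\ell$ for $t\ge t_1+\ell^3$. Since $y_0$ and $\ell$ are arbitrary and $V$ is uniformly Lipschitz in $y$, the Proposition follows.
\end{proof}

\section{Proof of the spreading properties}

\subsection{Lower bound for the population.}

\begin{lem}\label{lem:seed}
Let $b\ge\alpha^*$, and assume that $\sup_{x\ge b't^{3/2}}\rho\to0$ for all $b'>b$. Let $J$ be a compact subset of $(0,(\alpha^*)^2/b)$. Then for large $t$,
\begin{equation}\label{eq:seed}
(\forall x\in t^{3/2}J)\qquad\int_{|x'-x|\le4t^{5/4}}\rho(t,x')\,dx'\ge t^{-4}.
\end{equation}
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{lem:seed}]
Choose $k>1$ and $\eta>0$ such that $b'=k^{3/2}\alpha^*>b$ and $\max J<b'(k^2+\eta)^{-3/2}$. This is possible since $b'k^{-3}=(\alpha^*)^2/b'$. Define $T$ by $x=b'T^{3/2}$. Then $(k^2+\eta)T\le t\le\Lambda T$ for a fixed $\Lambda$, which we take large.

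\medskip\noindent\textbf{\# Step 1: Travelling ahead of the front.} Let $h_1(s)=kT\vt^*(s/T)$ on $[0,T]$. Define a nondecreasing function $h_2$ by
\[ h_2\Big(\int_0^sh_1\Big)=(kT)^{3/2}\xi^*(s/T),\qquad 0\le s\le T, \]
and extend it by its final value $x$. Then $\frac14\int\dot h_1^2+\frac14\int\dot h_2^2=k^2T$. Consider the event
\[ -1\le B^1-h_1\le T\ \text{ on }[0,T],\qquad -1\le B^2-h_2\le T^{5/4}\ \text{ on }[0,\Lambda T^2]. \]
Without the shifts $h_i$, its probability would be at least $cT^{-3/2}$. By the Cameron-Martin formula and H\"older's inequality, its probability is at least $(cT^{-3/2})^{r/(r-1)}e^{-rk^2T}$ for every $r>1$. This is at least $e^{-k^2T-o(T)}$ as $r\to1$ slowly.

Take the starting point in a compact set charged by $f^0$. On this event $h_1\le\Theta\le\Lambda T$ on $[0,T]$. As $h_2$ is nondecreasing, $Y_s\ge b's^{3/2}-C$ on $[0,T]$, and $|Y_T-x|\le2T^{5/4}$. The assumption gives $\W_T\ge e^{T-o(T)}$. By \eqref{eq:FK}, the mass of $f(T)$ in $\{|x'-x|\le2T^{5/4},\ \theta\le\Lambda T\}$ is at least $e^{(1-k^2)T-o(T)}$.

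\medskip\noindent\textbf{\# Step 2: Growing on the spot.} Let $\chi(x')=\cos\frac{x'-x}{2T^{5/4}}$ and $\zeta(\theta)=\cos\frac{\theta-1}{3\Lambda T}$, each extended by zero beyond its first zeros. For $T\le s\le\Lambda T$, the function $N(s)=\iint f(s)\chi\zeta$ satisfies
\[ N'\ge\Big(1-o(1)-\sup_{\operatorname{supp}\chi}\rho\Big)N . \]
Suppose that the supremum exceeds $T^{-1/5}$. By Lemma \ref{lem:apriori}, $\rho\ge\frac12T^{-1/5}$ on a subinterval of $\operatorname{supp}\chi$ of length $cT^{-6/5}$. Traits above $3\Lambda T$ are negligible by \eqref{eq:crude}, so $N\ge cT^{-1/5-12/5-5/4}>T^{-4}$. Thus $N'\ge(1-o(1))N$ whenever $N\le T^{-4}$. Together with Step 1 this gives
\[ N(t)\ge\min\left(T^{-4},e^{t-k^2T-o(T)}\right)\ge t^{-4}.\qedhere \]
\end{proof}

\subsection{A saturated zone remains saturated.}

\begin{prop}\label{prop:sat}
Let $J,K$ be compact intervals of $(0,\infty)$ with $\max K<3\min K$, and let $\xi$ be interior to $J$. Assume that \eqref{eq:seed} holds for large $t$, and that $\sup_{x\in t^{3/2}J}\int_{\theta\notin tK}f\,d\theta$ is negligible. Then for all $\eta>0$ and $\Lambda>1$, as $T\to\infty$,
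\[ \rho(t,\xi T^{3/2})\to1,\qquad \int_{\operatorname{dist}(\theta/T,K)>\eta}f(t,\xi T^{3/2},\theta)\,d\theta\to0, \]
uniformly for $(1+\eta)T\le t\le\Lambda T$. In particular $\xi$ is saturated.
\end{prop}

\begin{proof}[\bf Proof of Proposition \ref{prop:sat}]
Let $K_j$ be the closed $j\eta$-neighbourhood of $K$. We may assume $\eta$ so small that $K_3\subset(\beta,3\beta)$ for some $\beta>0$, and $\Lambda\ge\beta$.

\medskip\noindent\textbf{\# Step 1: A reference solution.} For $t\ge T$, let $g$ solve the equation in \eqref{eq:main} on $\R\times TK_3$, with Neumann conditions and with its own density $\rho_g$. Its datum at time $T$ is $f(T){\bf 1}_{\theta\in TK}$ on $T^{3/2}J$, extended periodically in $x$. In the variable $y=x/\sqrt{\beta T}$ this is \eqref{eq:aux}. By Lemma \ref{lem:apriori} and our assumptions, Proposition \ref{prop:relax} applies with $R=CT^{3/4}$. Writing $V_g=1-\rho_g\le1$, we get
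\begin{equation}\label{eq:calm}
\sup_{t\ge T+T^{4/5}}\ \sup_x|V_g|\to0,\qquad \int_T^{\Lambda T}\sup_x(V_g)_+\,dt=o(T).
\end{equation}
The integral $n(t,\theta)$ of $g$ over a period satisfies $\partial_tn\le\partial_{\theta\theta}n+n\sup_x(V_g)_+$. At time $T$ it is supported in $TK$, with mass $O(T^2)$. By \eqref{eq:calm} and the Gaussian tail of the heat kernel,
\begin{equation}\label{eq:stay}
\int_{\theta\notin TK_1}n(t,\theta)\,d\theta\le Ce^{-cT},\qquad T\le t\le\Lambda T .
\end{equation}

\noindent\textbf{\# Step 2: Weak-strong stability.} Extend $g$ by zero to all traits. Let $0\le\psi(\theta)\le1$ be smooth, equal to $1$ on $TK_1$ and supported in $TK_2$, with $|\psi''|\le C$. For $0<\kappa\le\frac12$ define
\[ \Gamma=f^\kappa g^{1-\kappa},\qquad \mathsf e=\kappa f+(1-\kappa)g-\psi\Gamma,\qquad V_\kappa=\kappa V+(1-\kappa)V_g . \]
Since $\Gamma\le2\kappa\sqrt{fg}+(1-2\kappa)g$, we have $\mathsf e\ge\kappa(\sqrt f-\sqrt g)^2$. The geometric mean is concave, so that on the support of $\psi$,
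\[ \partial_t\Gamma\ge\theta\partial_{xx}\Gamma+\partial_{\theta\theta}\Gamma+V_\kappa\Gamma . \]
The reaction terms in the evolution of $\mathsf e$ combine as
\[ \kappa Vf+(1-\kappa)V_gg-V_\kappa\psi\Gamma=V_\kappa\mathsf e+\kappa(1-\kappa)(V-V_g)(f-g). \]
The last term has integral $-\kappa(1-\kappa)(\rho-\rho_g)^2\le0$ with respect to $\theta$. This sign replaces the comparison principle.

Let $\Phi(x)=\phi\big(\sqrt{\kappa/T}\,(x-\xi T^{3/2})\big)$ and $\mathcal E=\iint\mathsf e\,\Phi$. We obtain
\[ \mathcal E'\le\iint\Big(\frac{\kappa\theta}T+V_\kappa\Big)\mathsf e\,\Phi+\iint|\psi''|\,\Gamma\Phi
\le\Big((3\Lambda+1)\kappa+\sup_x(V_g)_+\Big)\mathcal E+C_\kappa e^{-cT}, \]
where $c$ does not depend on $\kappa$. Here we have used \eqref{eq:crude} for $\theta>3\Lambda T$, and H\"older's inequality with \eqref{eq:stay} and Lemma \ref{lem:apriori} for the term in $\psi''$.

At time $T$ we have $\mathsf e=\kappa f{\bf 1}_{\theta\notin TK}$ on $T^{3/2}J$, and $\int\mathsf e\,d\theta\le C\sqrt T$ elsewhere. So $\mathcal E(T)\le C_\kappa e^{-c\sqrt\kappa\,T}$. By Gronwall's lemma and \eqref{eq:calm},
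\[ \mathcal E(t)\le\exp\left(\big((3\Lambda+1)\Lambda\kappa-c\sqrt\kappa+o(1)\big)T\right),\qquad T\le t\le\Lambda T . \]
We fix $\kappa$ so small that this is negligible. By the Cauchy-Schwarz inequality, the function $x\mapsto\int|f-g|\,d\theta$ has a negligible integral over $|x-\xi T^{3/2}|\le1$. For $t\ge T+3$ it is $CT$-Lipschitz, by Lemma \ref{lem:apriori} and \eqref{eq:fisher}. Hence it is negligible at every point of this interval. Both limits now follow from \eqref{eq:calm} and \eqref{eq:stay}, the latter being made pointwise by \eqref{eq:fisher}.

Since $T$ is a continuous parameter, the points $(t,\xi T^{3/2})$ cover, for large times, the zone $\xi\Lambda^{-3/2}\le x/t^{3/2}\le\xi(1+\eta)^{-3/2}$. So $\xi$ is saturated.
\end{proof}

\subsection{Position of the front and spatial sorting.}

\begin{proof}[\bf Proof of Theorem \ref{thm:spread}]
Let $b$ be the infimum of the numbers $b'\ge\alpha^*$ such that $\sup_{x\ge b't^{3/2}}\rho\to0$, and let $a=(\alpha^*)^2/b$. By \eqref{eq:linear} and \eqref{eq:num},
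\[ 1.28<a\le\alpha^*\le b\le\tfrac43 . \]
By Lemma \ref{lem:seed} and \eqref{eq:linear}, Proposition \ref{prop:sat} applies to every compact interval $J\subset(1.28,a)$, with $K=[0.53,1.47]$. Hence $a$ is saturated.

Lemmas \ref{lem:LD} and \ref{lem:path} then show that $\sup_{x\ge b't^{3/2}}\rho$ is negligible as soon as $b'-\alpha^*>\frac12(\alpha^*-a)$. Therefore
\[ b-\alpha^*\le\frac12(\alpha^*-a)=\frac{\alpha^*}{2b}(b-\alpha^*)\le\frac12(b-\alpha^*). \]
We conclude that $a=b=\alpha^*$.
\end{proof}

\begin{lem}[Ancestral lineages]\label{lem:lineage}
For every $\delta>0$ there is $a\in(1,\alpha^*)$ such that
\[ \E\left[\W_t;\ Y_t\ge at^{3/2},\ \|\gamma_t-\gamma^*\|_\infty\ge\delta\right] \]
is negligible. In particular $\sup_{x\ge at^{3/2}}\int_{|\theta/t-\theta^*|\ge\delta}f\,d\theta$ is negligible.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{lem:lineage}]
The functional $\I_{\alpha^*}$ is lower semicontinuous, with compact sublevel sets in $\{\xi(1)\ge1\}$. By Lemma \ref{lem:path}, it exceeds $1$ at every path with $\xi(1)\ge\alpha^*$ and $\|\gamma-\gamma^*\|_\infty\ge\delta$. By compactness, its infimum over $\{\xi(1)\ge a,\ \|\gamma-\gamma^*\|_\infty\ge\delta\}$ exceeds $1$ when $a$ is close to $\alpha^*$. Since $\alpha^*$ is saturated, Lemma \ref{lem:LD} applies.
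\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:sort}]
Let $\delta$ be small, and take $a>\alpha^*-\delta$ as in Lemma \ref{lem:lineage}. Apply Proposition \ref{prop:sat} with $K=[\theta^*-\delta,\theta^*+\delta]$, with $J\subset(a,\alpha^*)$, and with $\eta\le\delta$ such that $\xi(1+\eta)^{-3/2}>a$. Uniformly for $\eps\le x/t^{3/2}\le a$, the density carried by the traits with $|\theta(x/\xi)^{-2/3}-\theta^*|>2\delta$ tends to zero. The zone $a\le x/t^{3/2}\le\alpha^*+\delta$ is covered by Lemma \ref{lem:lineage}, and beyond it $\rho\to0$. It remains to choose $\delta$ small compared with $\eps$.
\end{proof}

\section{Convergence to the travelling wave}

In this Section $T\to\infty$ along a sequence. We call $(t_T,x_T)$ a \emph{front sequence} if $t_T/T\to1$ and $x_T/T^{3/2}\to\alpha^*$.

\subsection{The local limit.}

\begin{lem}\label{lem:local}
Along a front sequence, a subsequence of $u_T(s,y)=\rho(t_T+s,x_T+y\sqrt T)$ converges locally uniformly on $\R^2$ to a solution $0\le u\le1$ of \eqref{eq:KPP}.
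\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{lem:local}]
Fix a small $\delta$. Integrate \eqref{eq:duh} in $\theta$, with $h\in[\frac12,1]$, at points such that $|s|,|y|\le\sqrt T$. Since $|V|\le C\sqrt T$, three contributions are negligible:
\begin{itemize}
\item starting traits $\theta>3T$, by \eqref{eq:crude};
\item starting traits $\theta\le3T$ with $|\theta/T-\theta^*|>\delta$, by \eqref{eq:kernel} and Lemmas \ref{lem:apriori} and \ref{lem:lineage};
\item paths whose trait moves by more than $\delta T$, by \eqref{eq:crude} and because their probability is $O(e^{-cT^2})$.
\end{itemize}
In the variable $y$, the remaining kernels are Gaussians $G_{d\tau}$ with $|d-\theta^*|\le2\delta$. Each differs from $G_{\theta^*\tau}$ by at most $C\delta\,G_{2\theta^*\tau}$.

The inequality in \eqref{eq:duh} and the first bound of Lemma \ref{lem:apriori} now give $u_T\le C$ for $|s|,|y|\le\sqrt T$. As $\delta$ is arbitrary, the identity in \eqref{eq:duh} gives
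\[ u_T(s+h)=G_{\theta^*h}*u_T(s)+\int_0^hG_{\theta^*\tau}*(u_T-u_T^2)(s+h-\tau)\,d\tau+o(1), \]
locally uniformly in $(s,y)$ and uniformly in $h\in[\frac12,1]$. For fixed $s$ the first two terms are equicontinuous in $(h,y)$. So a subsequence converges to a bounded entire solution of \eqref{eq:KPP}. Comparison with the logistic equation gives $u\le1$.
\end{proof}

\subsection{The linearised problem at the edge of the front.}

\begin{lem}\label{lem:edge}
There is a continuous function $\omega:\R_+\to(0,1]$, with $\omega(0)=1$, which has the following property. For each small $\delta>0$ there are $\eta\in(0,\delta]$ and, for large $T$, positive functions $L=L_{T,\delta}$ on
\[ D=\left\{|t/T-1|\le\eta,\ |x/T^{3/2}-\alpha^*|\le\eta\right\} \]
such that:
\begin{enumerate}
\item[(a)] $\partial_t\log L=\lambda c^*+O(\delta)$ and $\sqrt T\,\partial_x\log L=-\lambda+O(\delta)$ on $D$;
\item[(b)] $\sup_D(\rho-L)_+$ is negligible;
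\item[(c)] along a front sequence $\log L\le o(T)$, and if $L$ stays bounded then $\rho\ge L\,\omega(L)-o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{lem:edge}]
Take $\sigma$ from Lemma \ref{lem:opt}, and extend $\vt^*$ by $\theta^*$ for $s>1$. Define
\begin{gather*}
\mathcal G=\Big\{|T^{-3/2}Y_{\sigma T}-\xi^*(\sigma)|\le\delta,\ \sup_{\sigma\le s\le2}|T^{-1}\Theta_{sT}-\vt^*(s)|\le\delta\Big\},\\
L(t,x)=e^{t-\sigma T}\,\E\left[\W_{\sigma T}{\bf 1}_{\mathcal G}\,G_{A_t-A_{\sigma T}}(x-Y_{\sigma T})\right].
\end{gather*}
Let $\rho_{\mathcal G}\le\rho$ be the contribution of $\mathcal G$ to $\rho$ in \eqref{eq:FK}. Conditioning on the endpoint, we have
\begin{equation}\label{eq:bridge}
\rho_{\mathcal G}(t,x)=L(t,x)\,{\bf E}_{t,x}\exp\Big(-\int_{\sigma T}^t\rho(r,Y_r)\,dr\Big).
\end{equation}
Here ${\bf E}_{t,x}$ is the expectation for a probability carried by $\mathcal G$. Under it, given $\Theta$ and $Y_{\sigma T}$, the path $Y$ is a Brownian bridge to $x$ run with the clock $A$.

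\medskip\noindent\textbf{\# Step 1: Proof of (a).} Since $\alpha^*-\xi^*(\sigma)=2\lambda\int_\sigma^1\vt^*$, on $\mathcal G$ and for $(t,x)\in D$ we have
\begin{equation}\label{eq:slope}
\frac{x-Y_{\sigma T}}{2(A_t-A_{\sigma T})}=\frac{\lambda+O(\delta)}{\sqrt T},\qquad \Theta_t=(\theta^*+O(\delta))T .
\end{equation}
So every Gaussian in the definition of $L$ has logarithmic derivative $-(\lambda+O(\delta))/\sqrt T$ in $x$, and $\theta^*\lambda^2+O(\delta)$ in $t$. With \eqref{eq:disp} this gives (a).

\medskip\noindent\textbf{\# Step 2: Proof of (b).} We have $\rho_{\mathcal G}\le L$ and
\[ (\rho-\rho_{\mathcal G})(t,x)\le e\,\E\left[\W_{t-1}{\bf 1}_{\mathcal G^c}\,G_{A_t-A_{t-1}}(x-Y_{t-1})\right]. \]
Take $a$ from Lemma \ref{lem:lineage}, applied with $\delta/3$, and then take $\eta$ small. The part $Y_{t-1}<a(t-1)^{3/2}$ is negligible by \eqref{eq:crude}, \eqref{eq:kernel} and Lemma \ref{lem:apriori}. On the other part we bound the Gaussian by $1$. On $\mathcal G^c$, either $\|\gamma_{t-1}-\gamma^*\|_\infty\ge\delta/3$, or $\Theta$ moves by $\delta T/3$ during $[t-1,2T]$. The first case is negligible by Lemma \ref{lem:lineage}. The second has negligible probability given the past, while the mass of $f(t-1)$ in $\{x\ge0\}$ is $O(T^2)$.

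\medskip\noindent\textbf{\# Step 3: Proof of (c).} A bridge of length $A$, read from its endpoint, can be written $B(v)-\frac vAB(A)$ for a Brownian motion $B$. For $\nu>0$ it is bounded by $\sqrt T(Z+\nu v/T)$, where
\[ Z=2\sup_{v\ge0}\Big(\frac{|B(v)|}{\sqrt T}-\frac{\nu v}{2T}\Big) \]
is finite, with a law depending only on $\nu$. For $\delta\le\nu$ we deduce from \eqref{eq:slope} that
\begin{equation}\label{eq:back}
\frac{Y_{t-\tau}-x}{\sqrt T}=-2\lambda\int_{t-\tau}^t\vt^*(r/T)\,dr+O(\nu\tau+Z),\qquad0\le\tau\le t-\sigma T .
\end{equation}
We fix $\nu$ small, independently of $\delta$. We assume $t/T\to1$ and work on the event $Z\le\sqrt T$, whose probability tends to one. Since $\Delta(s)\ge c(1-s)$, \eqref{eq:back} gives
\begin{equation}\label{eq:ahead}
T^{-3/2}Y_{sT}-\alpha^*s^{3/2}\ge\left(T^{-3/2}x-\alpha^*\right)+c(1-s)-o(1),\qquad\sigma\le s\le t/T .
\end{equation}

First let $x=(\alpha^*+\eps)T^{3/2}$ with $0<\eps<\eta$. By \eqref{eq:ahead} and Theorem \ref{thm:spread}, the integral in \eqref{eq:bridge} is negligible. So $L\le2\rho\le1$ at this point. Since $\eps$ is arbitrary, (a) gives $\log L\le o(T)$ along front sequences.

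Now let $(t,x)$ run along a front sequence. For the same reason, the times $r\le t-\eta T/10$ give a negligible contribution to the integral in \eqref{eq:bridge}. For $\tau\le\eta T/10$ the point $(t-\tau,Y_{t-\tau})$ lies in $D$. By (a), \eqref{eq:back} and \eqref{eq:disp},
\[ \log\frac{L(t-\tau,Y_{t-\tau})}{L(t,x)}\le-\lambda(c^*-2\theta^*\lambda)\tau+C(\nu\tau+Z)\le-c\tau+CZ . \]
By (b), the integral in \eqref{eq:bridge} is at most $Ce^{CZ}L(t,x)+o(1)$, with $C$ independent of $\delta$. This proves (c), with $\omega(r)=E\exp(-Ce^{CZ}r)$.
\end{proof}

\subsection{Identification of the profile.}

\begin{proof}[\bf Proof of Theorem \ref{thm:wave}]
By Theorem \ref{thm:spread}, $X(T)\sim\alpha^*T^{3/2}$, and it suffices to prove the convergence along front sequences $(T,x_T)$. We extract subsequences freely.

\medskip\noindent\textbf{\# Step 1: If $L(T,x_T)\to\infty$, then $\rho(T,x_T)\to1$.} By (a) and (c) there is $\tau_T$ such that $L(\tau_T,x_T)=1$, with $T-\tau_T\to\infty$ and $T-\tau_T=o(T)$. By (c), $\rho(\tau_T,x_T)\ge r:=\omega(1)/2$ for large $T$.

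Let $0<\eps<\frac14$. Entire solutions $0\le u\le1$ of \eqref{eq:KPP} are uniformly Lipschitz, and nonzero nonnegative solutions tend to $1$ locally uniformly \cite{AW}. By comparison, there is $s_\eps$ such that $u(0,0)\ge r$ implies $u(s,0)\ge1-\eps$ for $s\ge s_\eps$. By Lemma \ref{lem:local}, for large $T$ and all $t\in[\tau_T,T]$,
\[ \rho(t,x_T)\ge r\quad\Longrightarrow\quad|\rho(\cdot,x_T)-1|\le2\eps\ \text{ on }[t+s_\eps,t+2s_\eps]. \]
Since $1-2\eps\ge r$, we can iterate from $\tau_T$ up to $T$. This proves the claim.

\medskip\noindent\textbf{\# Step 2: The limit at $(T,X(T))$.} Let $u$ be a limit given by Lemma \ref{lem:local}, so that $u(0,0)=\frac12$. For fixed $\delta$, $L(T,X(T))$ is bounded by Step 1, and is at least $\frac12-o(1)$ by (b). By (a), a subsequence of $L(T+s,X(T)+y\sqrt T)$ converges to a positive function $\ell_\delta(s,y)$, with
\[ \nabla\log\ell_\delta=(\lambda c^*,-\lambda)+O(\delta),\qquad \ell_\delta\,\omega(\ell_\delta)\le u\le\ell_\delta . \]
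In particular $u(0,+\infty)=0$. Let $y_\delta$ solve $\ell_\delta(0,y_\delta)=1$. These points are bounded above because $u(0,y_\delta)\ge\omega(1)$, and bounded below because $\ell_\delta(0,0)\ge\frac12$. Letting $\delta\to0$, we find $k>0$ such that, with $z=y-c^*s$,
\[ k\,\omega(ke^{-\lambda z})\le e^{\lambda z}u\le k . \]

Let $U_k$ be the translate of $U$ such that $e^{\lambda z}U_k(z)\to k$ at $+\infty$. The function $\Psi(s,z)=e^{\lambda z}|u-U_k(z)|$ is bounded, and tends to $0$ as $z\to+\infty$, uniformly in $s$. Since $|u-U_k|$ is a subsolution of the linearisation of \eqref{eq:KPP} at $0$,
\[ \partial_s\Psi\le\theta^*\partial_{zz}\Psi+(c^*-2\theta^*\lambda)\partial_z\Psi . \]
Hence, for all $\tau>0$,
\[ \Psi(s,z)\le\big(G_{\theta^*\tau}*\Psi(s-\tau,\cdot)\big)\big(z+(c^*-2\theta^*\lambda)\tau\big). \]
The right-hand side tends to $0$ as $\tau\to\infty$, because $c^*>2\theta^*\lambda$. So $u=U_k(z)$, and $u(0,0)=\frac12$ gives $U_k=U$.

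\medskip\noindent\textbf{\# Step 3: Conclusion.} Let $y_T=(x_T-X(T))/\sqrt T$. If $y_T$ is bounded, Step 2 applies. If $y_T\to+\infty$, then $L(T,x_T)\to0$ by (a), and $\rho(T,x_T)\to0$ by (b). If $y_T\to-\infty$, then $L(T,x_T)\to\infty$, and $\rho(T,x_T)\to1$ by Step 1. In each case $\rho(T,x_T)-U(y_T)\to0$.
\end{proof}

\section*{Appendix}

\begin{proof}[\bf Proof of Lemma \ref{lem:apriori}]
Let $T\ge1$ and $t\le T$. By \eqref{eq:crude}, $\int\theta f\,d\theta\le3T\rho+C$. Integrating \eqref{eq:main}, we see that $N(t)=\int\rho(t,x+y\sqrt T)\phi(y)\,dy$ satisfies
\[ N'\le4N+C-N^2/\pi,\qquad N(0)\le C . \]
So $N\le C$ on $[0,T]$, which gives the first bound.

For the second bound, integrate $f(T)\le eP_1f(T-1)$ in $\theta$. Starting traits below $3T$ contribute at most $C\sqrt T\,N(T-1)$ by \eqref{eq:kernel}. The others contribute at most $C$ by \eqref{eq:crude}.

Finally, $\sup_{A\ge\tau}|G_A'(x)|\le C\min(\tau^{-1},x^{-2})$, and this function has integral $C\tau^{-1/2}$. Differentiating \eqref{eq:duh} with $h=1$, we get
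\[ \int|\partial_xf(t)|\,d\theta\le C\|\rho(t-1)\|_\infty+C\int_0^1\tau^{-1/2}\|(V\rho)(t-\tau)\|_\infty\,d\tau\le Ct .\qedhere \]
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lem:LD}]
For a starting point $(x,\theta)$ with $\theta\le C_0$, we have $E\,e^{(Y_t-x)/\sqrt t}=E\,e^{A_t/t}\le e^{Ct}$. So the starting points $x<-\Lambda t^{3/2}$ contribute at most $e^{(C-\Lambda)t}$, which is negligible for large $\Lambda$. The other starting points have total mass $O(t^{3/2})$, and their rescaled positions lie in $[-\Lambda,o(1)]$.

The path $\gamma_t$ is a continuous function of its starting point and of the processes $t^{-1}B^1(t\,\cdot)$ and $t^{-3/2}B^2(t^2\,\cdot)$, for the locally uniform topology. These are independent Brownian motions of variance $2s/t$. By Schilder's theorem and the contraction principle \cite{DZ}, $\gamma_t$ satisfies the large deviation upper bound with speed $t$ and rate $\I$, uniformly over these starting points.

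Since $a$ is saturated, for every $\eps>0$ and large $t$ we have $\W_t\le e^{t(1-\Pi_\eps(\gamma_t))}$, where
\[ \Pi_\eps(\gamma)=(1-\eps)\left|\{s>\eps:\ \eps s^{3/2}<\xi(s)<(a-\eps)s^{3/2}\}\right| . \]
This functional is bounded and lower semicontinuous. The upper bound in Varadhan's lemma \cite{DZ} shows that the remaining contribution has exponential rate at most $1-\inf_F(\I+\Pi_\eps)$. The sublevel sets of $\I$ in $\{\xi(1)\ge1\}$ are compact, and $\I+\Pi_\eps$ increases to $\I_a$ as $\eps\to0$. Hence this infimum exceeds $1$ for small $\eps$.
\end{proof}

\end{document}
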